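\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\mathbf d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\ga}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{KAM rigidity of affine Abelian actions on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

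\begin{document}

\begin{abstract}
We prove that every Diophantine affine $\Z^k$ action on a torus is KAM rigid, with no restriction on its linear part. We deduce a dichotomy for all linear $\Z^k$ actions: either almost every affine action with the given linear part is KAM rigid, or none is. The main step is a tame splitting of the cohomology in an anisotropic scale of norms. An example shows that no such splitting need exist in the usual $C^r$ scale.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two kinds of Abelian actions on tori are well known to be rigid under perturbation. Moser \cite{Mo} linearized commuting circle diffeomorphisms close to simultaneously Diophantine rotations, and his theorem was extended to toral translations in \cite{DF,WX,P}. At the other extreme, Damjanovi\'c and Katok \cite{DK} proved local rigidity for $\Z^k$ actions by automorphisms without rank one factors. Products of the two kinds were studied in \cite{DF,CD}.

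A general affine action also has a parabolic part. Damjanovi\'c, Fayad and Saprykina \cite{DFS} considered two commuting unipotent matrices, one of which is of step 2, meaning that $(A-I)^2=0$. They proved a dichotomy. Either every affine action with this linear part has a rank one factor which prevents rigidity, or almost every such action is KAM rigid under volume preserving perturbations. The problem behind their work is to classify all affine Abelian actions on the torus in terms of KAM rigidity; see \cite[Observations 2 and 3]{DFS}. To our knowledge their theorem is the strongest one available on this problem. It leaves out unipotent actions with no step-2 element, unipotent actions of $\Z^k$ with $k\ge3$, and linear parts which combine unipotent blocks with other eigenvalues.

Here we carry out the classification for all $k$, all dimensions and all linear parts, up to a null set of translation parts. The perturbations are not required to preserve volume.

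We start from the mechanism used by Damjanovi\'c and Tanis \cite{DT} on Heisenberg nilmanifolds. In a Schr\"odinger representation, after a partial Fourier transform, their two generators become independent translations of a plane. The equation for the first generator is solved by summing along a line. The second generator then expresses all the obstructions through the defect in the cocycle equation. The outcome is a tame splitting, which drives a KAM iteration. On a torus, such a plane is provided by any orbit of rank at least two of the dual action on frequencies.

The difficulty is that a dual orbit of higher step is a polynomial surface. A region of large frequencies on it can be surrounded by a ring of much smaller ones, and then the tame estimates are false (Theorem~\ref{thm:example}). Our main observation is that these rings disappear if the coordinates of a frequency are given very unequal weights. In a suitable anisotropic gauge, every unipotent orbit is comparable to its tangent plane (Lemma~\ref{lem:linear}), and a tame splitting exists. The resulting norms are not preserved by changes of coordinates. For this reason we keep the perturbed action fixed throughout the iteration and only update the conjugacy.

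Several other ingredients are borrowed. The double summation is the higher rank trick of \cite{KS,KK,DK}. Resonances are treated by Moser's argument \cite{Mo}, as in \cite{DFS}, from where we also take the words \emph{resonance} and \emph{locked}. The Newton step in a moving frame is a standard device of KAM theory \cite{Z,LGJV}.

\subsection{Setting}\label{setting}
Let $k,d\ge1$, and let
\[
\rho(g)x=A_gx+\alpha_g,\qquad g\in\Z^k,\quad A_g\in GL(d,\Z),\quad \alpha_g\in\T^d,
\]
be an affine action on $\T^d=\R^d/\Z^d$. Let $g_1,\dots,g_k$ be a basis of $\Z^k$, and put $a_i=\rho(g_i)$, $A_i=A_{g_i}$, $\alpha_i=\alpha_{g_i}$. The actions with linear part $A$ are parametrized by the compact Abelian Lie group
\[
\cT(A)=\{\alpha\in(\T^d)^k:\ (A_i-I)\alpha_j=(A_j-I)\alpha_i\text{ for all }i,j\},
\]
which we equip with Haar measure. Let $\Lambda$ be the finite set of joint eigenvalues $\la:\Z^k\to\C^*$ of $A$. Let $\Lambda_1$ consist of the unitary ones, together with the trivial character.

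The \emph{dual action} on frequencies is $g*m=(A_g^T)^{-1}m$. Write $S_m$ for the stabilizer of $m\in\Z^d$, and $e_m(x)=e^{2\pi\ii\, m\cdot x}$. For $g\in S_m$ we have
\[
e_m\circ\rho(g)=\chi_m(g)e_m,\qquad \chi_m(g)=e^{2\pi\ii\, m\cdot\alpha_g},
\]
so $\chi_m$ is a character of $S_m$. A \emph{resonance} is a vector $m\in\Z^d\setminus\{0\}$ whose stabilizer has rank at least $k-1$.

\begin{definition}\label{def:dio}
The action $\rho$ is \emph{Diophantine} if there are $\gamma,\tau>0$ such that for every resonance $m$ and every $\la\in\Lambda_1$, some $g\in S_m$ satisfies
\[
|g|\le\gamma^{-1}|m|^\tau,\qquad |\chi_m(g)-\la(g)|\ge\gamma|m|^{-\tau}.
\]
The linear part $A$ is \emph{locked} if there is a resonance $m$ such that $\chi_m$ is trivial for every $\alpha\in\cT(A)$.
\end{definition}

For translations, the first condition is the simultaneous Diophantine condition. It is vacuous if $A$ has no rank one factor. If $A$ is locked, then every affine action with linear part $A$ has a nontrivial toral factor, generated by the orbit of $m$, on which a subgroup of rank at least $k-1$ acts trivially.

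\subsection{Result on cohomological rigidity}
We identify vector fields with maps $\T^d\to\R^d$, and write $\Vect_0$ for the smooth ones of zero average. Put
\[
T_gv=A_g^{-1}\,v\circ\rho(g),\qquad L_g=T_g-I,\qquad T_i=T_{g_i},\qquad L_i=L_{g_i}.
\]
The first two coboundary operators are
\[
\dd_1v=(L_iv)_{i},\qquad \dd_2Y=(L_iY_j-L_jY_i)_{i,j},
\]
where $Y=(Y_1,\dots,Y_k)$. In Section~\ref{norms} we attach to $A$ an integer $\kappa\ge1$ and norms $\|\cdot\|_s$, $s=0,1,2,\dots$, such that
\begin{equation}\label{compare}
C_s^{-1}\|u\|_{C^s}\le\|u\|_s\le C_s\|u\|_{C^{\kappa s+d+1}}.
\end{equation}
The norm of a tuple is the largest norm of its entries.

\begin{theorem}\label{thm:split}
If $\rho$ is Diophantine, there are an integer $\sigma\ge0$ and a linear map $K:\Vect_0^k\to\Vect_0$ such that $K\dd_1=I$ and, for all $s$,
\begin{equation}\label{split}
\|KY\|_s\le C_s\|Y\|_{s+\sigma},\qquad \|Y-\dd_1KY\|_s\le C_s\|\dd_2Y\|_{s+\sigma}.
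\end{equation}
\end{theorem}

\subsection{Results on KAM rigidity}
A \emph{perturbation} of $\rho$ is a $k$-tuple of commuting diffeomorphisms $F_i=a_i+f_i$ with $f_i\in C^\infty(\T^d,\R^d)$. We call it \emph{admissible} if there are a probability measure $\mu$, invariant under all the $F_i$, and a vector $z\in\R^d$ such that
\begin{equation}\label{adm}
\int f_i\,d\mu=(A_i-I)z,\qquad 1\le i\le k.
\end{equation}
For translations this says that some invariant measure has the unperturbed rotation vectors. Volume preserving perturbations of zero average, the class considered in \cite{DFS}, are admissible. Admissibility is also necessary for the existence of a conjugacy $H=\id+h$ with $f$ and $h$ small, as one sees by integrating $f_i\circ H=h\circ a_i-A_ih$.

\begin{definition}\label{def:kam}
The action $\rho$ is \emph{KAM rigid} if there are an integer $\ell\ge 1$ and positive constants $\eta$, $C_r$ with the following property. For every admissible perturbation with $\|f\|_{C^\ell}\le\eta$ there is a $C^\infty$ diffeomorphism $H=\id+h$ such that
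\[
F_i\circ H=H\circ a_i\quad(1\le i\le k),\qquad \|h\|_{C^r}\le C_r\|f\|_{C^{\ell r}}\quad(r\ge1).
\]
\end{definition}

\begin{theorem}\label{thm:kam}
Every Diophantine affine $\Z^k$ action on $\T^d$ is KAM rigid. If the perturbation preserves volume, then so does the conjugacy.
\end{theorem}

\begin{theorem}\label{thm:dichotomy}
Let $A:\Z^k\to GL(d,\Z)$ be any homomorphism.
\begin{enumerate}
\item If $A$ is not locked, then almost every affine action with linear part $A$ is Diophantine, and hence KAM rigid.
\item If $A$ is locked, then no affine action with linear part $A$ is KAM rigid. For unipotent $A$, rigidity fails already among volume preserving perturbations of zero average.
\end{enumerate}
\end{theorem}

The definition of KAM rigidity in \cite{DFS} asks for a bound on the conjugacy with the loss of a fixed number of derivatives. Definition~\ref{def:kam} allows a proportional loss. The next result shows that this change is unavoidable in higher step.

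\begin{theorem}\label{thm:example}
There is a Diophantine affine $\Z^2$ action on $\T^{14}$ with unipotent linear part and the following property. Let $\eta,B>0$, and let $r,r'$ be positive integers with $18r'+6<19r$. Then some volume preserving perturbation of zero average has $\|f\|_{C^{r'}}\le\eta$ and is smoothly conjugate to the action, while every smooth conjugacy $\id+h$ has $\|h\|_{C^r}\ge B$.
\end{theorem}

\begin{remark}
Every nontrivial element of this action has step 7, and Theorem~\ref{thm:kam} applies to it. For $A$ not locked, we do not decide whether an action in the null set of non-Diophantine ones can be KAM rigid.
\end{remark}

\subsection{Structure of the paper}
Section~\ref{s:split} contains the linear theory, and Section~\ref{s:kam} the iteration. The dichotomy is proved in Section~\ref{s:dich}, and the example is constructed in Section~\ref{s:ex}. Routine properties of the norms are checked in the appendix. The constants $c,C,C_s$ are positive, may depend on $\rho$, and may change from line to line.

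\section{Proof of Theorem~\ref{thm:split}}\label{s:split}

\subsection{The dual action}
Split the frequency space as $\R^d=U\oplus U'$. Here $U$ is the largest subspace on which the dual action is unipotent, and $U'$ is its invariant complement. Both are rational.

\begin{lemma}\label{lem:torsion}
There is an integer $q\ne0$, depending only on $A$, such that after a suitable translation of the origin, $e^{2\pi\ii\, m\cdot\alpha_g}=1$ for all $g\in\Z^k$ and $m\in q(U'\cap\Z^d)$. If $\rho$ is Diophantine, or if $A$ is not locked, then all resonances lie in $U$.
\end{lemma}

\begin{proof}
For suitable integers $t_i$, the matrix $\sum t_i(A_i^T-I)$ is invertible on $U'$. The Cayley--Hamilton theorem on $U'$ then gives a finite integer combination $P=\sum p_gA_g$ with $P^T|_{U'}=0$ and $q:=\sum p_g\ne0$. Choose $x_0\in\T^d$ with $qx_0=\sum p_g\alpha_g$. Summing the identities $(A_{g'}-I)\alpha_g=(A_g-I)\alpha_{g'}$ with weights $p_g$, we get
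\[
q\,(\rho(g')x_0-x_0)=P\alpha_{g'}.
\]
The right side is annihilated by $U'\cap\Z^d$, so we may take $x_0$ as the new origin.

If a resonance has a nonzero $U'$ component, then a multiple $m$ of this component is a resonance in $q(U'\cap\Z^d)$. Since $\chi_m$ does not depend on the origin, it is trivial for every $\alpha$. Thus $A$ is locked and $\rho$ is not Diophantine.
\end{proof}

The next lemma combines known arguments \cite{Kz,St,DK}.

\begin{lemma}\label{lem:hyp}
Suppose that all resonances lie in $U$. There are $b_1,b_2\in\Z^k$ such that, for all $m\in\Z^d\setminus U$ and $n\in\Z^2$,
\[
|n|\le C\log\big(|m|+|(n_1b_1+n_2b_2)*m|\big).
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be a Galois orbit of joint eigenvalues of the dual action on $U'$. Their values are algebraic units. Hence the homomorphism $\mathrm{Log}_\Omega(g)=(\log|\la(g)|)_{\la\in\Omega}$ has discrete image, and its coordinates sum to zero. By Kronecker's theorem, $\ker\la$ has finite index in $\ker\mathrm{Log}_\Omega$. The subspace of $U'$ fixed by $\ker\la$ is rational and nonzero, and it contains no resonance. So the image of $\mathrm{Log}_\Omega$ has rank at least two.

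Choose $b_1,b_2$ with linearly independent images under every $\mathrm{Log}_\Omega$. This excludes only finitely many proper algebraic sets. For $g=n_1b_1+n_2b_2$ and every $\Omega$ we then have $\max_{\la\in\Omega}|\la(g)|\ge e^{c|n|}$.

Let $m_\la$ be the components of $m$ in the generalized eigenspaces. Their entries lie in a fixed number field and have bounded denominators, and the Galois group permutes the $m_\la$. For some $\Omega$, all $m_\la$ with $\la\in\Omega$ are nonzero. Taking the field norm of a nonzero entry gives $|m_\la|\ge c|m|^{-C}$. Also,
\begin{equation}\label{jordan}
c(1+|n|)^{-d}|\la(g)||m_\la|\le|g*m_\la|\le C(1+|n|)^{d}|\la(g)||m_\la|.
\end{equation}
Therefore $|g*m|\ge c(1+|n|)^{-d}e^{c|n|}|m|^{-C}$, which proves the lemma.
\end{proof}

\subsection{Anisotropic norms}\label{norms}
Let $d_0=\dim U$. Choose linear coordinates $m_1,\dots,m_d$ on the frequency space, integer valued on $\Z^d$, such that the first $d_0$ vanish on $U'$, the others vanish on $U$, and the dual action on $U$ is lower triangular. Put
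\[
p_i=(2kd+1)^{d_0-i}\quad(i\le d_0),\qquad p_i=1\quad(i>d_0),\qquad\kappa=\max_i p_i,
\]
and define
\[
\ga m=\max\{1,|m_1|^{p_1},\dots,|m_d|^{p_d}\},\qquad \|u\|_s=\sum_{m\in\Z^d}\ga m^s|\hat u(m)|.
\]
Then $c(1+|m|)\le\ga m\le C(1+|m|)^\kappa$, which gives \eqref{compare}.

On $U$ the dual action extends to $x\in\R^k$ by $x*m=\exp(\cN_x)m$. The matrices $\cN_x$ commute, depend linearly on $x$, are strictly lower triangular, and are rational for $x\in\Z^k$. Since $p_1\ge\dots\ge p_{d_0}$,
\begin{equation}\label{poly}
\ga{x*m}\le C(1+|x|)^{\kappa d}\ga m,\qquad m\in U.
\end{equation}
It follows that $\ga{g*m}\le C_g\ga m$ on all of $\R^d$, for each fixed $g\in\Z^k$.

Let $\Pi_N$, for $N\ge1$, be the truncation of Fourier series to $\ga m\le N$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:norms}
For scalar, vector or matrix valued functions, and integers $s,t\ge0$, the following hold.
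\begin{enumerate}
\item $\|Du\|_s\le C\|u\|_{s+1}$, $\|u\circ\rho(g)\|_s\le C_{s,g}\|u\|_s$, and $\|u\|_s^2\le\|u\|_0\|u\|_{2s}$.
\item $\|\Pi_Nu\|_{s+t}\le N^t\|u\|_s$, $\|u-\Pi_Nu\|_s\le N^{-t}\|u\|_{s+t}$, and $\|\Pi_Nu\|_s\le CN^{s+d}\|u\|_{C^0}$.
\item $\|uv\|_s\le C_s(\|u\|_s\|v\|_0+\|u\|_0\|v\|_s)$. If $\|u\|_0\le1/2$, then $\|(I+u)^{-1}-I\|_s\le C_s\|u\|_s$.
\item If $h:\T^d\to\R^d$ has $\|h\|_{C^1}\le1$, then
\[
\|u\circ(\id+h)\|_s\le C_s\big(\|u\|_{C^{\kappa(s+d+1)}}+\|u\|_{C^1}\|h\|_{s+d+1}\big).
\]
\end{enumerate}
\end{lemma}

The exponents $p_i$ were chosen to make the next lemma true.

\begin{lemma}\label{lem:linear}
For $m\in U\cap\Z^d$ and $x\in\R^k$, the ratio of the numbers
\[
\max\{\ga m,\ga{x*m}\}\qquad\text{and}\qquad\max\{\ga m,\ga{\cN_xm}\}
\]
is bounded above and below by positive constants independent of $m$ and $x$. Consequently,
\begin{equation}\label{convex}
\ga{(tx)*m}\le C\max\{\ga m,\ga{x*m}\},\qquad0\le t\le1.
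\end{equation}
\end{lemma}

\begin{proof}
Let $N$ be either of the two numbers, and put $l_i(x)=(\cN_xm)_i$. We prove by induction on $i\le d_0$ that both $|l_i(x)|$ and $|(x*m)_i|$ are at most $CN^{1/p_i}$. For $i=1$ this holds because $l_1=0$ and $(x*m)_1=m_1$.

Let $i>1$ and $M=N^{1/p_{i-1}}$. Write $x=y+x'$, where $x'$ lies in the common kernel of $l_1,\dots,l_{i-1}$ and $y$ is orthogonal to that kernel. These linear forms have rational coefficients of size at most $CM$, with bounded denominators. If they all vanish, then $y=0$. Otherwise let $B$ be the matrix whose rows are a maximal independent subset of them. Then
\[
y=B^T(BB^T)^{-1}Bx,\qquad\det(BB^T)\ge c,
\]
and $|Bx|\le CM$ by induction. Cramer's rule gives $|y|\le CM^{2k}$.

The first $i-1$ coordinates of $\cN_{x'}m$ vanish. So the first $i$ coordinates of $x'*m-m$ are $0,\dots,0,l_i(x')$, and applying $\exp\cN_y$ does not change them. Thus $(x*m)_i=(y*m)_i+l_i(x')$, and
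\begin{align*}
|(x*m)_i-m_i-l_i(x)|&=\big|\big((\exp\cN_y-I-\cN_y)m\big)_i\big|\\
&\le C(1+|y|)^dM\le CM^{2kd+1}=CN^{1/p_i}.
\end{align*}
By the definition of $N$, the number $|m_i|$ and one of $|(x*m)_i|$, $|l_i(x)|$ are at most $N^{1/p_i}$. This completes the induction.

Finally, \eqref{convex} follows because $\ga{\cN_{tx}m}\le\ga{\cN_xm}$.
\end{proof}

Call an increasing function $\Phi:[1,\infty)\to[1,\infty)$ \emph{almost linear} if $\Phi(N)\le CN(1+\log N)^C$ for some $C$. This class is closed under composition.

\begin{lemma}\label{lem:convex}
Suppose that all resonances lie in $U$. There are an almost linear function $\Phi$ and a finite set of pairs in $\Z^k$ with the following property. Every dual orbit $\cO\subset\Z^d\setminus\{0\}$ of non-resonant vectors admits a pair $(b_1,b_2)$ from this set such that, for $m\in\cO$, the map
\[
\Z^2\ni n\mapsto m(n):=(n_1b_1+n_2b_2)*m
\]
is injective, and
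\begin{equation}\label{qc}
\ga{m(n')}\le\Phi\big(\max\{\ga{m(n)},\ga{m(n'')}\}\big)
\end{equation}
whenever $n'$ is within distance $1$ of the segment $[n,n'']$.
\end{lemma}

\begin{proof}
Replacing $m$ by $m(n)$, we may assume that $n=0$ in \eqref{qc}. If $\cO\subset U$, take two of the $g_i$ which are independent modulo $S_m$, and apply \eqref{convex} and \eqref{poly}.

Otherwise take the pair from Lemma~\ref{lem:hyp}. The stabilizer of $m$ in $\Z^2$ is bounded, hence trivial. Let $N$ be the maximum in \eqref{qc}. By Lemma~\ref{lem:hyp}, both $|n''|$ and $|n'|$ are at most $C(1+\log N)$. The $U$ component of $m(n')$ is now controlled by \eqref{poly}. The other components are controlled by \eqref{jordan}, because $\log|\la(n_1b_1+n_2b_2)|$ is linear in $(n_1,n_2)$ and so attains its maximum on a segment at an endpoint.
\end{proof}

\subsection{Twisted scalar equations}
Assume now that $\rho$ is Diophantine, and fix $\la\in\Lambda$. In this subsection $T_g$ acts on complex functions by $T_gu=\la(g)^{-1}u\circ\rho(g)$, and $L_g,\dd_1,\dd_2$ are defined accordingly. These operators also act on formal Fourier series, and
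\[
|\widehat{T_gu}(m)|=|\la(g)|^{-1}|\hat u(g*m)|.
\]

\begin{proposition}\label{prop:scalar}
The conclusion of Theorem~\ref{thm:split} holds for these operators on smooth functions of zero average.
\end{proposition}

\begin{proof}
For each $g\in\Z^k$ choose a lattice path from $0$ to $g$ which has at most $C|g|$ steps and stays within distance $C$ of the segment $[0,g]$. Telescoping along it gives $L_g=\sum_jP_{g,j}L_j$. Each $P_{g,j}$ is a sum of at most $C|g|$ terms $\pm T_{g'}$ with $g'$ on the path. For $y=(y_1,\dots,y_k)$ put $y_g=\sum_jP_{g,j}y_j$. We take one-step paths for the generators, so that $y_{g_i}=y_i$. Then
\begin{equation}\label{defect}
L_gy_{g'}-L_{g'}y_g=\sum_{i,j}P_{g,j}P_{g',i}(L_jy_i-L_iy_j),
\end{equation}
and $y_g=L_gu$ if $y=\dd_1u$.

We define $v=Ky$ separately on each dual orbit $\cO\ne\{0\}$. Since $\ga m^{-d-1}$ is summable, it suffices to prove
\begin{equation}\label{pointwise}
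\ga m^s|\hat v(m)|\le C_s\|y\|_{s+\sigma},\qquad
\ga m^s|(y_i-L_iv)^\wedge(m)|\le C_s\|\dd_2y\|_{s+\sigma},
\end{equation}
with constants independent of the orbit. In each case, the formula for $v$ will give $v=u$ when $y=\dd_1u$.

\smallskip
\emph{Case 1: $\cO\subset U$ and $\la$ is not unitary.} Fix $g$ with $|\la(g)|>1$. By \eqref{poly}, functions with spectrum in $U$ satisfy
\[
\|T_g^nu\|_s\le C_s|\la(g)|^{-n}(1+n)^{\kappa ds}\|u\|_s,\qquad n\ge0.
\]
So on these functions $L_g$ has an inverse which is bounded in each norm. Put $v=L_g^{-1}y_g$. Then
\begin{equation}\label{inverse}
y_i-L_iv=L_g^{-1}(L_gy_i-L_iy_g),
\end{equation}
and \eqref{pointwise} follows from \eqref{defect}.

\smallskip
\emph{Case 2: $\cO$ is resonant and $\la$ is unitary.} Here $\cO\subset U$. Apply Definition~\ref{def:dio} to a shortest vector $m^0$ of $\cO$, obtaining $g\in S_{m^0}$. As the action is Abelian, $L_g$ acts on functions with spectrum in $\cO$ as the scalar $\zeta=\chi_{m^0}(g)\la(g)^{-1}-1$. For every $m\in\cO$, both $|g|$ and $|\zeta|^{-1}$ are at most $C\ga m^\tau$. Put $v=\zeta^{-1}y_g$, so that \eqref{inverse} holds again.

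Since $g*m=m$, we have $\cN_gm=0$, and the whole line $\R g$ fixes $m$. By \eqref{poly}, $\ga m\le C\ga{g'*m}$ for every $g'$ on the path to $g$. Hence
\[
\ga m^s|\widehat{P_{g,j}u}(m)|\le C_s|g|\,\|u\|_s.
\]
Together with \eqref{defect}, this gives \eqref{pointwise} for any integer $\sigma\ge2\tau$.

\smallskip
\emph{Case 3: the remaining orbits.} Now $\cO$ is non-resonant, and either $\la$ is unitary or $\cO\cap U=\emptyset$. Take $b_1,b_2$ from Lemma~\ref{lem:convex}. For some fixed integer $\beta\ge 0$,
\[
|\la(n_1b_1+n_2b_2)|^{-1}\le C\ga m^\beta\ga{m(n)}^\beta.
\]
This is clear for unitary $\la$, and follows from Lemma~\ref{lem:hyp} otherwise. For $Q\subset\Z^2$ and smooth $u$, the sum
\[
\Sigma_Qu(m)=\sum_{n\in Q}\big(T_{n_1b_1+n_2b_2}u\big)^\wedge(m)
\]
therefore converges absolutely. Given an almost linear $\Psi$, say that $Q$ is \emph{$\Psi$-good for $m$} if $\ga m\le\Psi(\ga{m(n)})$ for all $n\in Q$. In that case, since $n\mapsto m(n)$ is injective,
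\begin{equation}\label{good}
\ga m^s|\Sigma_Qu(m)|\le C_{s,\Psi}\|u\|_{s+2\beta+1}.
\end{equation}

Divide the line $Q_0=\Z\times\{0\}$ into the rays $Q_+=Q_0\cap\{n_1\ge0\}$ and $Q_-=Q_0\cap\{n_1<0\}$. Define two formal series by
\[
\hat v^\pm(m)=\mp\Sigma_{Q_\pm}y_{b_1}(m).
\]
For smooth $u$, telescoping gives $\mp\Sigma_{Q_\pm}L_{b_1}u(m)=\hat u(m)$. Hence
\begin{equation}\label{ray}
(y_i-L_iv^\pm)^\wedge(m)=\mp\Sigma_{Q_\pm}(L_{b_1}y_i-L_iy_{b_1})(m).
\end{equation}
One of the two rays is $\Phi$-good for $m$. Otherwise, a bad point from each ray would contradict \eqref{qc} with $n'=0$. Let $\epsilon(m)$ be the sign of a good ray, and put $\hat v(m)=\hat v^{\epsilon(m)}(m)$. The first estimate in \eqref{pointwise} follows from \eqref{good}.

For the second estimate, let $\epsilon=\epsilon(m)$ and $m'=g_i*m$. We have
\[
|(y_i-L_iv)^\wedge(m)|\le|(y_i-L_iv^\epsilon)^\wedge(m)|+C|\hat v^\epsilon(m')-\hat v(m')|.
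\]
The first term is bounded as required by \eqref{ray}, \eqref{good} and \eqref{defect}. The second term vanishes unless $\epsilon(m')\ne\epsilon$, and then it equals $C|\Sigma_{Q_0}y_{b_1}(m')|$. This sum is the obstruction to solving the equation for $b_1$.

Suppose then that $\epsilon(m')\ne\epsilon$. The ratio of $\ga{m'(n)}$ to $\ga{m(n)}$ is bounded above and below. So both rays, and hence $Q_0$, are $\Psi$-good for $m'$, where $\Psi(N)=C\Phi(CN)$.

We claim that one of the half-planes $\{n_2\ge0\}$, $\{n_2<0\}$ is $\Psi\circ\Phi$-good for $m'$. If not, take bad points $n,n''$, one in each. The segment joining them passes within distance $1$ of a point $n'\in Q_0$, and
\[
\ga{m'}\le\Psi(\ga{m'(n')})\le\Psi\circ\Phi\big(\max\{\ga{m'(n)},\ga{m'(n'')}\}\big)<\ga{m'},
\]
which is absurd.

Finally let $\phi=L_{b_1}y_{b_2}-L_{b_2}y_{b_1}$. Over either half-plane, the first term of $\phi$ sums to zero and the second telescopes to the boundary. Thus
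\[
\Sigma_{Q_0}y_{b_1}(m')=\Sigma_{\{n_2\ge0\}}\phi(m')=-\Sigma_{\{n_2<0\}}\phi(m').
\]
We apply \eqref{good} to the good half-plane, and then \eqref{defect}. Only finitely many pairs $(b_1,b_2)$ occur, so the constants are uniform. This proves \eqref{pointwise}.
\end{proof}

\subsection{Vector fields}
The passage to vector fields is triangular, as in \cite{DT}.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
We prove the statement for functions with values in any finite dimensional complex representation $V$ of $\Z^k$ whose joint eigenvalues lie in $\Lambda$. We use induction on $\dim V$. Dimension one is Proposition~\ref{prop:scalar}.

Let $V'\subset V$ be an invariant line, let $\pi:V\to V/V'$ be the projection, and let $\iota$ be a linear section of $\pi$. Let $K'$ and $K''$ be the operators for $V'$ and $V/V'$. Put
\[
R''=\pi Y-\dd_1K''\pi Y,\qquad Y'=Y-\dd_1\iota K''\pi Y-\iota R''.
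\]
Then $Y'$ takes values in $V'$, and $\dd_2Y'=\dd_2Y-\dd_2\iota R''$. Define $KY=\iota K''\pi Y+K'Y'$. Since
\[
Y-\dd_1KY=\iota R''+(Y'-\dd_1K'Y'),
\]
the estimates \eqref{split} hold with the sum of the two losses. The operator $\dd_1$ is injective on functions of zero average for $V'$ and for $V/V'$, hence for $V$. The second estimate in \eqref{split}, applied to $Y=\dd_1u$, therefore gives $K\dd_1u=u$. To finish, take $V=\C^d$ and pass to real parts.
\end{proof}

\section{Proof of Theorem~\ref{thm:kam}}\label{s:kam}

Fix an admissible perturbation $F_i=a_i+f_i$ of the Diophantine action $\rho$. For a smooth map $h:\T^d\to\R^d$, put $H=\id+h$ and
\[
E_i=E_i(h)=A_ih-h\circ a_i+f_i\circ H,\qquad\e=\e(h)=\|E\|_{C^0}.
\]
Thus $F_i\circ H=H\circ a_i+E_i$, and we want to solve $E(h)=0$. Set
\[
r_1=\sigma+d+1,\qquad r_0=3r_1,\qquad\delta_s=\|f\|_{C^{\kappa s}},\qquad M_s=M_s(h)=\|h\|_s+\delta_s.
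\]
Up to and including Proposition~\ref{prop:step} we assume that $M_{r_0}\le\eta_0$, where $\eta_0$ is small and depends only on $\rho$. Then $H$ is a diffeomorphism, and $H$, $H^{-1}$ and $F_i$ are uniformly bounded in $C^2$. All constants below are independent of $f$, $h$ and $N$.

We pull the error back by setting
\[
Y_i=\big(D(H\circ a_i)\big)^{-1}E_i.
\]
Lemma~\ref{lem:norms} gives $\|Y\|_s\le C_s(\|E\|_s+\|h\|_{s+1}\|E\|_0)$, and hence
\begin{equation}\label{EY}
\|E\|_s+\|Y\|_s\le C_sM_{s+d+1}\quad(s\ge0),\qquad\|Y\|_s\le C\|E\|_s\quad(s<r_0).
\end{equation}

\subsection{The commutator operator}

\begin{lemma}\label{lem:comm}
We have $\|\dd_2Y\|_{C^0}\le C\|E\|_{C^1}^2$.
\end{lemma}

\begin{proof}
Let $J=D(H\circ a_i\circ a_j)$, which is symmetric in $i$ and $j$. Taylor's formula gives $F_i\circ F_j\circ H=H\circ a_i\circ a_j+Z_{ij}$, where
\[
Z_{ij}=E_i\circ a_j+DF_i(H\circ a_j)E_j+O(\e^2).
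\]
The first term equals $JT_jY_i$. The second equals
\[
D(F_i\circ H\circ a_j)Y_j=JY_j+D(E_i\circ a_j)Y_j.
\]
Since $F_i$ and $F_j$ commute, $Z_{ij}-Z_{ji}$ is integer valued. It is also small, so it vanishes. Thus $J(L_jY_i-L_iY_j)=O(\|E\|_{C^1}^2)$.
\end{proof}

\subsection{The conjugation operator}

\begin{lemma}\label{lem:conj}
For every smooth vector field $v$,
\[
\e(h+DH\,v)\le C\big(\|Y-\dd_1v\|_{C^0}+\|E\|_{C^1}\|v\|_{C^0}+\|v\|_{C^0}^2\big).
\]
\end{lemma}

\begin{proof}
For $\Delta=DH\,v$ we have
\[
E_i(h+\Delta)=E_i+DF_i(H)\Delta-\Delta\circ a_i+O(\|v\|_{C^0}^2).
\]
Here $DF_i(H)\Delta=D(H\circ a_i)v+DE_i\,v$ and $\Delta\circ a_i=D(H\circ a_i)T_iv$. So the first three terms on the right add up to $D(H\circ a_i)(Y_i-L_iv)+DE_i\,v$.
\end{proof}

\subsection{The constant part}
Let $\bar Y$ be the Lebesgue average of $Y$. Admissibility is used only in the following lemma.

\begin{lemma}\label{lem:const}
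If $Y=\bar Y+\dd_1v+R$ with $v$ smooth, then
\[
\operatorname{dist}(\bar Y,\dd_1\R^d)\le C\big(\e^2+\e\|v\|_{C^1}+\|R\|_{C^0}\big).
\]
\end{lemma}

\begin{proof}
Take $\mu$ and $z$ from \eqref{adm}. The maps $G_i=H^{-1}\circ F_i\circ H$ preserve $\nu=(H^{-1})_*\mu$. Lifting to $\R^d$, write $G_i=a_i+A_i\tilde Y_i$. By Taylor's formula, $\tilde Y_i=Y_i+O(\e^2)$. The equation $F_i\circ H=H\circ G_i$ reads
\[
A_ih+f_i\circ H=A_i\tilde Y_i+h\circ G_i.
\]
Integrating it against $\nu$ gives
\[
\int\tilde Y\,d\nu=-\dd_1\Big(z+\int h\,d\nu\Big)\in\dd_1\R^d.
\]
Moreover $v\circ a_i=v\circ G_i+O(\e\|v\|_{C^1})$, so that
\[
\int\dd_1v\,d\nu=\dd_1\int v\,d\nu+O(\e\|v\|_{C^1}).
\]
It remains to integrate $\bar Y=Y-\dd_1v-R$ against $\nu$.
\end{proof}

\subsection{The iterative scheme}

\begin{proposition}\label{prop:step}
If $M_{r_0}(h)\le\eta_0$, there is a smooth map $\Delta:\T^d\to\R^d$ such that, for all $s\ge0$ and $N\ge1$,
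\begin{enumerate}
\item[(a)] $\|\Delta\|_s\le C_sM_{s+r_0}$,
\item[(b)] $\|\Delta\|_0\le C_s(N^{r_0}\e+N^{-s}M_{s+r_0})$,
\item[(c)] $\e(h+\Pi_N\Delta)\le C_s(N^{r_0}\e^2+N^{-s}M_{s+r_0})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v_0=K(Y-\bar Y)$ and $R=Y-\bar Y-\dd_1v_0$. As $\dd_2$ commutes with averaging, Theorem~\ref{thm:split} gives $\|R\|_0\le C\|\dd_2Y\|_\sigma$. Choose $w\in\R^d$ with $|w|\le C|\bar Y|$ such that $\dd_1w$ is the orthogonal projection of $\bar Y$ onto $\dd_1\R^d$. Put
\[
v=v_0+w,\qquad\Delta=DH\,v.
\]
Then $\|v\|_s\le C_s\|Y\|_{s+\sigma}$. So (a) follows from \eqref{EY} and Lemma~\ref{lem:norms}(3).

Let $X=\|E\|_{\sigma+1}$. By \eqref{EY}, the numbers $\|v_0\|_{C^1}$, $\|v\|_{C^1}$, $\|E\|_{C^1}$ and $\|\Delta\|_0$ are at most $CX$. Since $Y-\dd_1v=R+\bar Y-\dd_1w$, Lemmas~\ref{lem:conj} and \ref{lem:const} give
\[
\e(h+\Delta)\le C(X^2+\|\dd_2Y\|_\sigma).
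\]
We split $\dd_2Y$ by $\Pi_N$, using Lemma~\ref{lem:comm} for the low frequencies and \eqref{EY} for the high ones. This yields
\begin{equation}\label{almost}
\e(h+\Delta)\le CN^{r_1}X^2+C_sN^{-s}M_{s+r_1}.
\end{equation}
Similarly $X\le CN^{r_1}\e+X'$, where
\[
X'=\|E-\Pi_NE\|_{\sigma+1}\le C_tN^{-t}M_{t+r_1+1}\qquad(t\ge0).
\]
Taking $t=s$ proves (b). Taking $t=0$ shows that $X'\le C$. With $t=s+r_1$ we then get
\[
N^{r_1}X^2\le CN^{3r_1}\e^2+CN^{r_1}X'\le CN^{r_0}\e^2+C_sN^{-s}M_{s+r_0}.
\]
Finally, $\e(\cdot)$ is Lipschitz in the $C^0$ norm, and $\|\Delta-\Pi_N\Delta\|_0\le C_sN^{-s}M_{s+r_0}$ by (a). So \eqref{almost} implies (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kam}]
Let $\ell=13\kappa r_0$ and $\delta=\delta_{13r_0}=\|f\|_{C^\ell}$, and assume that $\delta$ is small. Put $N_n=2^{(3/2)^n}$ and $h_0=0$. As long as $M_{r_0}(h_n)\le\eta_0$, take $\Delta_n$ from Proposition~\ref{prop:step} and set
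\[
h_{n+1}=h_n+\Pi_{N_n}\Delta_n.
\]

For $s\ge r_0$, (a) gives $M_s(h_{n+1})\le C_sN_n^{r_0}M_s(h_n)$. Now $\prod_{j<n}N_j\le N_n^2$, and $N_n$ grows faster than any exponential. So, with a new constant,
\begin{equation}\label{high}
M_s(h_n)\le C_sN_n^{3r_0}\delta_s\qquad(s\ge r_0).
\end{equation}
By (c) with $s=12r_0$, the errors $\e_n=\e(h_n)$ satisfy
\[
\e_{n+1}\le C_*\big(N_n^{r_0}\e_n^2+N_n^{-9r_0}\delta\big),\qquad\e_0\le\delta.
\]
Let $B=\max\{2C_*,2^{6r_0}\}$. If $B^2\delta\le1$, induction gives $\e_n\le BN_n^{-6r_0}\delta$. Then (b), again with $s=12r_0$, gives $\|\Delta_n\|_0\le CN_n^{-5r_0}\delta$. By (a) and \eqref{high}, $\|\Delta_n\|_{2r}\le C_rN_n^{3r_0}\delta_{2r+r_0}$. Interpolating,
\begin{equation}\label{final}
\|\Delta_n\|_r\le C_rN_n^{-r_0}(\delta\,\delta_{2r+r_0})^{1/2}.
\end{equation}
For $r=r_0$ this shows that $M_{r_0}(h_{n+1})\le C\delta$, with $C$ independent of $n$. So the iteration never stops if $\delta$ is small enough.

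By \eqref{final}, the $h_n$ converge in every norm to a smooth $h$ with $E(h)=0$, and $H=\id+h$ is a diffeomorphism. For $r\ge1$,
\[
\|h\|_{C^r}\le C_r\delta_{13r_0r}=C_r\|f\|_{C^{\ell r}}.
\]

If the $F_i$ preserve volume, then $\det DH$ is $\rho$-invariant. A nonzero frequency $m$ of a smooth invariant function has a finite orbit and trivial $\chi_m$, which Definition~\ref{def:dio} excludes. Hence $\det DH$ is constant, and so equals $1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:dichotomy}}\label{s:dich}

\subsection{Linear parts which are not locked}
Let $m$ be a resonance. By Lemma~\ref{lem:torsion} it lies in $U$, so
\[
S_m=\{g\in\Z^k:\cN_gm=0\}.
\]
By Cramer's rule, a subgroup of finite index in $S_m$ is generated by vectors of length at most $C|m|^k$.

For $g\in S_m$, the number $\chi_m(g)$, as a function of $\alpha$, is a character of $\cT(A)$. These characters are not all trivial on the identity component. Otherwise, with $q'$ the number of components of $\cT(A)$, the character $\chi_{q'm}$ would be trivial for all $\alpha$, and $A$ would be locked. The dual of a torus is torsion free. So one of the short generators above, say $g(m)$, gives a character which is nontrivial on the identity component.

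It follows that $\chi_m(g(m))$ is uniformly distributed on the circle as $\alpha$ ranges over $\cT(A)$. Put $\tau=k+d$. The set of $\alpha$ for which
\[
|\chi_m(g(m))-\la(g(m))|<\gamma|m|^{-\tau}
\]
for some resonance $m$ and some $\la\in\Lambda_1$ has measure at most $C\gamma\sum_{m\ne0}|m|^{-\tau}$. Letting $\gamma\to0$ proves part (1).

\subsection{Locked linear parts}

\begin{lemma}\label{lem:field}
Let $\rho$ be an affine action with locked linear part. For a suitable choice of the basis $g_1,\dots,g_k$, there is a smooth vector field $X$ such that:
\begin{enumerate}
\item $T_iX=X$ for $i\ge2$;
\item no smooth vector field $v$ satisfies $\dd_1v=(X,0,\dots,0)$;
\item either $X=\cos(2\pi m\cdot x)\,w$ with $m\ne0$ and $m\cdot w=0$, or $X$ vanishes on a nonempty compact $\rho$-invariant set.
\end{enumerate}
If $A$ is unipotent, the first alternative holds in (3).
\end{lemma}

\begin{proof}
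We will use the following consequence of telescoping:
\begin{equation}\label{obstruction}
L_1v=X\ \text{ and }\ \lim_{n\to\pm\infty}\widehat{T_1^nv}(m)=0\quad\Longrightarrow\quad\sum_{n\in\Z}\widehat{T_1^nX}(m)=0.
\end{equation}

\emph{Case 1: all resonances lie in $U$.} This includes the unipotent case. Let $m$ be a resonance with $\chi_m$ trivial for all $\alpha$. The group $S_m$ is the intersection of $\Z^k$ with a subspace, so we may assume that $g_2,\dots,g_k\in S_m$. Let $V\subset\R^d$ be the largest subspace on which $A$ is unipotent. It is dual to $U$ and has an invariant complement. Let $W\ne0$ be the subspace of $V$ fixed by $A_2,\dots,A_k$.

We take $X=\cos(2\pi m\cdot x)\,w$, with $w\in W\cap m^\perp$ chosen below. Then (1) and (3) hold. In proving (2) we may project $v$ to $V$.

Suppose that $g_1\in S_m$. Since $A_1-I$ is nilpotent on $W$, we can choose $w\in W\setminus(A_1-I)W$. The tuple $(tw,0,\dots,0)$ lies in $\cT(A)$ for every real $t$, so $m\cdot w=0$. A solution $v$ would satisfy $\hat v(m)\in W\otimes\C$ and $(A_1^{-1}-I)\hat v(m)=w/2$, contrary to the choice of $w$.

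Suppose that $g_1\notin S_m$. If the orbit of $m$ spans $U$, then $W=V$ has dimension at least two. If it does not, its annihilator in $V$ contains a nonzero vector fixed by $A$. In either case there is a nonzero $w\in W\cap m^\perp$. Now $|(ng_1)*m|$ grows at least linearly in $|n|$, while $A_1^{-n}$ grows polynomially on $V$. So \eqref{obstruction} applies to any smooth solution. But $(ng_1)*m=\pm m$ only for $n=0$, so the sum in \eqref{obstruction} equals $w/2\ne0$.

\smallskip
\emph{Case 2: there is a resonance in $U'$.} Let $U_0$ be a minimal nonzero rational invariant subspace of the span of its orbit. The matrices $A_g^T|_{U_0}$ generate a field over $\Q$. Embedding it in $\C$ gives a joint eigenvalue $\la\ne1$. The group $\la(\Z^k)$ has rank at most one, and its torsion subgroup is cyclic.

Take a nonzero $m\in q(U_0\cap\Z^d)$ and move the origin as in Lemma~\ref{lem:torsion}. Then $e_m\circ\rho(g)=e_{A_g^Tm}$ for all $g$, and $A_g^Tm=\pm m$ exactly when $\la(g)=\pm1$. The set
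\[
\{x:\ e_{g*m}(x)=1\text{ for all }g\}
\]
is compact, invariant and nonempty. The fields $X$ below vanish on it.

Let $V\subset\R^d$ now be the real subspace whose complexification is the sum of the generalized eigenspaces of $A$ for the Galois conjugates of $\la$. Let $W\ne0$ be the subspace of $V$ fixed by $\ker\la$. The field $X$ will take values in $W$, and again we may project $v$ to $V$.

Suppose that $\la(\Z^k)$ is infinite. Choose the basis so that $\la(g_2),\dots,\la(g_k)$ are roots of unity, and let $G'$ be generated by $g_2,\dots,g_k$. For a nonzero $w\in W$ put
\[
X=\sum_{g\in G'/\ker\la}T_g\big(\sin(2\pi m\cdot x)\,w\big).
\]
This is a finite sum, and (1) holds. If $\la(g)=-1$, then $A_g^2w=w$ and $A_g-I$ is invertible on $V$, so $A_gw=-w$. Hence $\hat X(m)$ equals $w/(2\ii)$ or $w/\ii$. No other point $(ng_1)*m$ lies in the spectrum of $X$, so the sum in \eqref{obstruction} is nonzero. On the other hand, the unit $\la(g_1)$ has conjugates both inside and outside the unit circle, and $m$ has a nonzero component in each corresponding eigenspace. So $|(ng_1)*m|$ grows exponentially as $n\to\pm\infty$, and \eqref{obstruction} applies to any smooth solution. This proves (2).

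Suppose that $\la(\Z^k)$ is finite, of order $n$. Choose the basis so that $\la(g_i)=1$ for $i\ge2$. Let $W'\supset W$ be the subspace of $V$ fixed by $A_2,\dots,A_k$. Since $A_1^n-I$ is nilpotent on $W'$, we can choose $w\in W'\setminus(A_1^n-I)W'$. In this last case we allow values in $W'$, and put $X=\sin(2\pi m\cdot x)\,w$. Then (1) holds. A solution $v$ would satisfy $\hat v(m)\in W'\otimes\C$ and
\[
(A_1^{-n}-I)\hat v(m)=\sum_{j=0}^{n-1}\widehat{T_1^jX}(m)=\frac{Bw}{2\ii},
\]
where $B=I$ for odd $n$, and $B=I-A_1^{-n/2}$ for even $n$. As $B$ is invertible on $W'$ and commutes with $A_1$, this contradicts the choice of $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(2)]
Let $\varphi^t$ be the flow of $X$. By property (1), the maps $a_1\circ\varphi^t,a_2,\dots,a_k$ commute. They generate an action $\rho^t(g)=\rho(g)+f_g^t$, with $f_g^t=O(t)$ in every $C^r$ norm for each fixed $g$.

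In the first alternative of (3), $\varphi^t=\id+tX$ preserves volume, and we let $\mu$ be Lebesgue measure. In the second, we let $\mu$ be a $\rho$-invariant probability measure on the compact set. In both cases $\mu$ is $\rho^t$-invariant and $\int f^t_{g_i}\,d\mu=0$ for all $i$. The identity
\[
f^t_{g+g'}=A_gf^t_{g'}+f^t_g\circ\rho^t(g')
\]
shows that $\int f^t_g\,d\mu=0$ for all $g$. So the perturbation is also admissible in the original basis.

If $\rho$ were KAM rigid, there would be conjugacies $\id+h_t$ with $h_t=O(t)$ in every $C^r$ norm. For small $t$ they satisfy
\[
h_t\circ a_i-A_ih_t=f^t_{g_i}\circ(\id+h_t).
\]
Along a sequence $t\to0$, the fields $h_t/t$ converge in $C^\infty$. The limit $v$ satisfies $\dd_1v=(X,0,\dots,0)$, contradicting (2).
\end{proof}

\section{Proof of Theorem~\ref{thm:example}}\label{s:ex}

\subsection{The action}
Identify the frequency lattice $\Z^{14}$ with the polynomials $P(\theta)$ of degree at most $6$ with coefficients in $\Z[\sqrt2]$. For $n\in\Z^2$ put
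\[
\xi(n)=n_1+\sqrt2\,n_2,\qquad A_n^T=\exp\big(\xi(n)\partial_\theta+n_2\partial_\theta^3\big).
\]
These operators are unipotent, commute and preserve the lattice. They satisfy $\|A_n\|\le C(1+|n|)^6$. The two real embeddings of $\Q(\sqrt2)$ identify the frequency space $\R^{14}$ with pairs of real polynomials.

If $P$ has leading term $c\theta^j$ with $j\ge1$, then $A_n^T$ adds $jc\,\xi(n)$ to the next coefficient. So $P$ has trivial stabilizer, and the resonances are the nonzero constants.

Define $\alpha_n\in\R^{14}$ by
\[
P\cdot\alpha_n=\big((\exp(\xi(n)\partial_\theta+n_2\partial_\theta^3)-I)\tilde P\big)(0),
\]
where $\tilde P$ is any primitive of $P$. Then $\alpha_{n+n'}=\alpha_n+A_n\alpha_{n'}$, so every real multiple of $\alpha$ defines an affine action. For a constant $c\ne0$ and $n\ne0$ we have $c\cdot\alpha_n=c\,\xi(n)\ne0$. Thus $A$ is not locked. By Theorem~\ref{thm:dichotomy} we may fix a Diophantine action $\rho$ with this linear part.

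\subsection{The perturbations}
Let $P_0=\e_0-\theta^2-\theta^6$, and let
\[
p(\xi,t)=\big(\exp(\xi\partial_\theta+t\partial_\theta^3)P_0\big)(0)=\e_0-\xi^2-360t^2-120t\xi^3-\xi^6.
\]
The origin is a nondegenerate local maximum of $p$. Fix $\e_0>0$ so small that the component $\Omega$ of $\{p>0\}$ containing the origin is bounded. Note that $p=0$ on $\partial\Omega$.

For large $R$, let $P_R(\theta)=R^{19}P_0(\theta/R)$. Choose $m\in\Z^{14}$ at bounded distance from the pair $(P_R,0)$. Then $m$ is a nonconstant polynomial, and $|m|\ge cR^{19}$. Put
\[
Q=\{n\in\Z^2:(\xi(n)/R,\,n_2/R^3)\in\Omega\},\qquad\psi=\operatorname{Re}\sum_{n\in Q}e_m\circ\rho(n).
\]
We have $0\in Q$ and $\hat\psi(m)=1/2$. Also $|n|\le CR^3$ on $Q$, so $Q$ has at most $CR^6$ elements.

Let $n$ lie in the symmetric difference of $Q$ and $Q+g_i$. Then $(\xi(n)/R,n_2/R^3)$ is within $C/R$ of $\partial\Omega$. Therefore all coefficients of
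\[
A_n^TP_R(\theta)=R^{19}p\big((\theta+\xi(n))/R,\ n_2/R^3\big)
\]
are $O(R^{18})$. Since $\|A_n\|\le CR^{18}$, we also have $|A_n^Tm|\le CR^{18}$. Consequently
\begin{equation}\label{ring}
\|\psi\circ a_i-\psi\|_{C^{r'}}\le C_{r'}R^{18r'+6}.
\end{equation}

The coefficients of $\theta^6$ in the two embeddings are independent invariant linear forms on frequencies. So the vectors fixed by $A$ form a space of dimension at least two, and it contains a unit vector $w$ with $m\cdot w=0$. The function $\psi$ is constant in the direction of $w$. Hence, for every $t>0$, the map $H=\id+t\psi w$ is a volume preserving diffeomorphism with inverse $\id-t\psi w$, and
\[
F_i:=H\circ a_i\circ H^{-1}=a_i+t(\psi\circ a_i-\psi)w.
\]
This perturbation preserves volume and has zero average. Take $t=\eta\,C_{r'}^{-1}R^{-18r'-6}$. By \eqref{ring}, $\|f\|_{C^{r'}}\le\eta$.

Let $\id+h$ be any smooth conjugacy. Then $H^{-1}\circ(\id+h)=\id+v$ commutes with $\rho$, so $\dd_1v$ is constant. By Theorem~\ref{thm:split}, $\dd_1$ is injective on $\Vect_0$, so $v$ is constant. It follows that $|\hat h(m)|=t/2$, and
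\[
\|h\|_{C^r}\ge c_r\,tR^{19r}=c_{r,r'}\,\eta\,R^{19r-18r'-6}.
\]
This exceeds $B$ when $R$ is large. The same bound holds for the inverse conjugacy. \qed

\appendix
\section{Proof of Lemma~\ref{lem:norms}}

Part (1) follows from $|m|\le C\ga m$, from $\ga{g*m}\le C_g\ga m$, and from the Cauchy--Schwarz inequality. Part (2) follows from the definitions, since at most $CN^d$ lattice points have $\ga m\le N$.

For (3) we use operator norms on matrices. We have $\ga{m^1+\dots+m^n}\le n^\kappa\max_j\ga{m^j}$. With $n=2$ this gives the product estimate. In general it gives
\[
\|u^n\|_s\le n^{\kappa s+1}\|u\|_s\|u\|_0^{n-1},
\]
and summing the Neumann series gives the estimate for the inverse.

For (4), put $t=s+d+1$ and $H=\id+h$. Let $\partial_i$ be the constant vector field with $\partial_ie_m=2\pi\ii\,m_ie_m$. Since $\ga m^{-d-1}$ is summable, every smooth $\phi$ satisfies
\begin{equation}\label{directional}
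\|\phi\|_s\le C\Big(\|\phi\|_{C^0}+\max_i\|\partial_i^{p_it}\phi\|_{C^0}\Big)\le C_s\|\phi\|_t.
\end{equation}
Fix $i$, and let $r=p_it\ge2$ and $Z=1+\|\partial_i^rh\|_{C^0}$. By the chain rule, $\partial_i^r(u\circ H)$ is a sum of terms
\[
D^ju(H)\big(\partial_i^{n_1}H,\dots,\partial_i^{n_j}H\big),\qquad n_l\ge1,\quad n_1+\dots+n_j=r.
\]
The Landau--Kolmogorov inequality on lines parallel to $\partial_i$ gives
\[
\|\partial_i^{n_l}H\|_{C^0}\le C_rZ^{(n_l-1)/(r-1)}.
\]
Let $\vartheta=(r-j)/(r-1)$. The interpolation inequality for $C^r$ norms gives $\|u\|_{C^j}\le C_r\|u\|_{C^1}^\vartheta\|u\|_{C^r}^{1-\vartheta}$. So each term is at most
\[
C_r\big(\|u\|_{C^1}Z\big)^\vartheta\|u\|_{C^r}^{1-\vartheta}\le C_r\big(\|u\|_{C^r}+\|u\|_{C^1}Z\big).
\]
Applying the first inequality of \eqref{directional} to $u\circ H$, and the second to $h$, proves (4). \qed

\end{document}
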